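\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\A}{\mathbb A}
\newcommand{\Ad}{\mathbf A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\mathrm e}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Log}{Log}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Manin's conjecture for singular varieties]{Manin's conjecture\\ for singular varieties of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a geometrically integral projective variety over $\Q$ whose dimension is large in terms of its degree. Suppose that each singularity of $X$ is toric or a double point of rank at least four. The singular locus may have codimension two, and $X$ need not be a complete intersection. We show that
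\begin{itemize}
\item[(i)] the Brauer--Manin obstruction is the only one to the Hasse principle and to weak approximation on a resolution of $X$;
\item[(ii)] Manin's asymptotic formula holds on a dense open subset of $X$ as soon as $X$ has a nonsingular rational point.
\end{itemize}
For arbitrary singularities, both questions are reduced to a weighted cone of bounded dimension.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Manin's conjecture}
The conjecture of Batyrev and Manin \cite{BM} predicts the number of rational points of bounded height on a variety from its geometry. Its form for singular varieties is due to Batyrev and Tschinkel \cite{BT2}. Most known cases depend on a group action or on the shape of the equations. An exception is the theorem of Browning and Heath-Brown \cite{BHB}, which covers every \emph{nonsingular} variety whose dimension is large in terms of its degree. We prove a theorem of this kind for singular varieties.

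Let $X\subset\PP^{n-1}$ be geometrically integral over $\Q$, with affine cone $\widehat X\subset\A^n$. Fix any norm $|\cdot|$ on $\R^n$. The height of a rational point is the norm of a primitive integer vector representing it. Let $N_U(B)$ count the rational points of height at most $B$ in a subset $U$ of $X$.

Let $\widetilde X\to X$ be a resolution, with canonical class $K$ and hyperplane class $L$. Let $\mathcal N$ be the cone of linear forms on $\Pic(\widetilde X)\otimes\R$ that are nonnegative on effective classes. Put
\begin{equation}\label{ab}
\begin{aligned}
a(X)&=\min\{t:\gamma(K+tL)\ge0\text{ for all }\gamma\in\mathcal N\},\\
b(X)&=\dim\{\gamma\in\mathcal N:\gamma(K+a(X)L)=0\}.
\end{aligned}
\end{equation}
The conjecture is as follows; see \cite{LST} for the role of thin sets.

\medskip\noindent
{\bf Conjecture M.} {\it Suppose that $X$ is rationally connected and $X(\Q)$ is Zariski dense. Then there are a set $U\subset X(\Q)$ with thin complement and a constant $C>0$ such that, as $B\to\infty$,}
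\begin{equation}\label{M}
N_U(B)\sim C B^{a(X)}(\log B)^{b(X)-1}.
\end{equation}

For a form of degree $d$, Birch's theorem \cite{Bi} requires the singular locus to have codimension greater than $(d-1)2^d$. The results of Schmidt \cite{Sch} and the recent improvement \cite{DW} also exclude singularities of small codimension. This is unavoidable for the Hardy--Littlewood formula, because such singularities can change the order of growth. Liu, Wu and Zhao \cite{LWZ} and Liu, Wen and Wu \cite{LWW} exhibited this on the cubic hypersurfaces
\begin{equation}\label{SQ}
x^3=Q(y_1,\dots,y_m)z,
\end{equation}
proving \eqref{M} with $b(X)=3$ for certain positive definite quadratic forms $Q$. Other work on singular cubics includes an asymptotic formula for one fourfold \cite{BMW}, general lower bounds \cite{KR}, and the existence of a zero in ten variables \cite{BBGW}. The theorems of \cite{BT1,TTT} need a group with a dense orbit. Our hypotheses involve only the degree, the dimension and the completed local rings of $X$.

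\subsection{Admissible singularities and cones}
A point of $X(\Qb)$ is \emph{admissible} if its completed local ring is isomorphic to
\begin{itemize}
\item[(T)] the completed local ring of a point on a normal toric variety, or
\item[(Q)] $\Qb[[t_1,\dots,t_s]]/(G)$, where $G$ has order two and its quadratic part has rank at least four.
\end{itemize}
Nonsingular points, abelian quotient singularities and normal ordinary double loci of every codimension are admissible. In (Q) the higher terms of $G$ are arbitrary.

A \emph{cone} is a geometrically integral closed subvariety $Y\subset\A^k$ over $\Q$, of positive dimension, that is stable under an action
\[
t\cdot u=(t^{d_1}u_1,\dots,t^{d_k}u_k),\qquad d_i\ge1.
\]
Suppose that $Y$ is rationally connected, by which we mean that a smooth projective model is so over $\Qb$. Take an equivariant projective resolution $\widetilde Y\to Y$. We define $a(Y)$ and $b(Y)$ by \eqref{ab}, using the finitely generated group $\Pic^{\Gm}(\widetilde Y)$ of linearized line bundles. Here \emph{effective} means having a nonzero invariant section, and $L$ is the trivial bundle, linearized so that the invariant sections of $jL$ are the functions of degree $j$.

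Write $\Ad=\Ad_{\rm f}\times\R$ for the ad\`eles. A nonempty $\Q^\times$-stable set $\mathcal U\subset Y(\Q)\setminus\{0\}$ is \emph{well distributed} if the finite limit
\begin{equation}\label{WD}
\mu(\Phi)=\lim_{B\to\infty}\frac1{B^{a(Y)}(\log B)^{b(Y)-1}}\sum_{u\in\mathcal U}\Phi(u,B^{-1}\cdot u)
\end{equation}
exists for every $\Phi\in C_c(Y(\Ad))$, and is positive whenever $\Phi\ge0$ and $\Phi(u,u)>0$ for some $u\in\mathcal U$. This is the analogue of Conjecture M for integral points on $Y$.

Finally, a variety has \emph{property} (BM) if the rational points of a smooth projective model are dense in its Brauer--Manin set.

\subsection{The results}
We use the convention $\dim\emptyset=-1$.

\begin{theorem}\label{thm1}
For every $d$ there is a constant $c(d)$ with the following property. Let $X\subset\PP^{n-1}$ be a geometrically integral variety of degree $d$ over $\Q$. Suppose that all points of $X$ outside a closed subset of dimension at most $\dim X-c(d)$ are admissible. Then
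\begin{itemize}
\item[(i)] $X$ has property {\rm(BM)};
\item[(ii)] if $X$ has a nonsingular rational point, there is a dense open $U\subset X$ for which \eqref{M} holds with $C>0$.
\end{itemize}
\end{theorem}

One consequence is that, for a larger bound on the codimension, Birch's theorem only needs to control the singular points at which the Hessian has very small rank.

\begin{corollary}\label{cor1}
Let $F\in\Z[x_1,\dots,x_n]$ be a form of degree $d\ge2$, and suppose that
\[
\{x\in\A^n:\nabla F(x)=0,\ \operatorname{rank}\operatorname{Hess}F(x)\le4\}
\]
has codimension greater than $c(d)$. Then the nonsingular locus of $F=0$ satisfies the Hasse principle and weak approximation. If it has a rational point, then on a dense open subset $U$,
\[
N_U(B)\sim\frac{\sigma_\infty\prod_p\sigma_p}{2\zeta(n-d)}B^{n-d},
\]
where $\sigma_p$ and $\sigma_\infty$ are the usual densities of zeros of $F$ in $\Z_p^n$ and in $|x|\le1$.
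\end{corollary}

Toric singularities produce new exponents. Let $p(r)$ be the number of partitions of $r$.

\begin{corollary}\label{cor2}
Let $\omega_1,\dots,\omega_r$ be a basis of a number field of degree $r\ge2$ whose Galois closure has group $S_r$. Let $F_0,\dots,F_r$ be integral forms of degree $e\ge2$ in $n$ variables. Suppose that the singular locus of each nontrivial $\Qb$-linear combination of them has sufficiently large codimension in terms of $r$ and $e$. If
\[
\operatorname{Norm}(\omega_1F_1+\dots+\omega_rF_r)=F_0^r
\]
has a nonsingular rational point, then on the open subset $U$ where $F_0\ne0$ we have $N_U(B)\sim CB^{n-re}(\log B)^{p(r)-1}$ with $C>0$.
\end{corollary}

With no hypothesis on the singularities we have the following reduction.

\begin{theorem}\label{thm2}
Let $X\subset\PP^{n-1}$ be geometrically integral of degree $d$ over $\Q$, contained in no hyperplane, with $\dim X\ge c(d)-1$. Then $\widehat X=f^{-1}(Y)$, where $f$ is a system of $k<c(d)$ integral forms of degrees $d_i\le d$, regular in the sense of \S2.1, and $Y\subset\A^k$ is a cone with weights $d_i$.

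For any such presentation with $f$ regular and $Y$ rationally connected, the following hold.
\begin{itemize}
\item[(i)] $a(X)=n-\sum d_i+a(Y)$ and $b(X)=b(Y)$.
\item[(ii)] If $Y$ has property {\rm(BM)}, so does $X$.
\item[(iii)] If $\mathcal U\subset Y(\Q)$ is well distributed and $U=\{[x]\in X(\Q):f(x)\in\mathcal U\}$ is Zariski dense, then \eqref{M} holds with $C>0$.
\end{itemize}
\end{theorem}

Example 3 in \S3.3 shows why Theorem \ref{thm1} restricts the singularities. The constant $c(d)$ is very large, so we do not recover the results of \cite{LWZ,LWW} for small $m$. We give no error terms, and we identify $C$ with the conjectured constant only in Corollary \ref{cor1}.

Replacing forms by boundedly many forms of high rank is an idea of Schmidt \cite{Sch}. It was developed by Cook and Magyar \cite{CM} and by Ananyan and Hochster \cite{AH}, and applied to smooth varieties by Erman, Sam and Snowden \cite{ESS}. Our starting observation is that the relations among the new forms can be read off from a single local ring of $X$.

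\section{The system $f(x)=u$}

\subsection{Regular systems}
The \emph{rank} of a form $g$ of degree at least two is the codimension of $\{\nabla g=0\}$ in $\A^n$. It is subadditive, since codimension is subadditive for intersections of affine cones.

Let $f=(f_1,\dots,f_k)$ consist of integral forms of degrees $1\le d_i\le d$, and put $D=\sum d_i$. Let $r(f)$ be the least rank of a nontrivial $\Qb$-linear combination of members having a common degree at least two. Put $r(f)=\infty$ if all members are linear. We call $f$ \emph{regular} if its linear members are independent and
\[
\min(n,r(f))\ge r_0(d,k).
\]
Here $r_0(d,k)\ge(d+2)k+5$ is large enough for the proof of Proposition \ref{circle}. Let $\Sigma\subset\A^n$ be the locus where the Jacobian matrix of $f$ has rank less than $k$.

\begin{lemma}\label{fibres}
If $f$ is regular, then $\dim\Sigma\le n-k-5$ and $f:\A^n\to\A^k$ is flat and surjective. Each fibre is geometrically integral, has trivial class group, and has only constant units.
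\end{lemma}

\begin{proof}
Fix $\lambda\ne0$ and consider the locus $\sum\lambda_i\nabla f_i=0$. It is empty if only linear forms occur. Otherwise the terms of top degree show that its dimension is at most $n-r(f)$. Letting $\lambda$ vary in $\PP^{k-1}$ gives the bound for $\Sigma$.

Hence the equations $f_i(x)=u_ix_0^{d_i}$ define a complete intersection of dimension $n-k\ge5$, nonsingular in codimension four. It is normal and connected, so it is geometrically integral. The same holds for its section by $x_0=0$. By Grothendieck \cite[XI.3.14, XII.3.7]{SGA}, it is locally factorial and its class group is freely generated by this section. This proves the assertions about the fibres. A morphism of smooth varieties with fibres of the expected dimension is flat.
\end{proof}

\subsection{The number of solutions}
We need the Birch--Schmidt formula uniformly in $u$, so we include a proof; compare \cite{Sch,BHB}. Write $\e(t)=e^{2\pi it}$, and $\|t\|$ for the distance from $t$ to $\Z$.

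\begin{proposition}\label{circle}
Let $f$ be regular, and fix $M\ge1$, $\xi\in\Z^n$ and $w\in C_c^\infty(\R^n)$. The images under $f$ of $w(x)\,dx$ and of Haar measure on $\xi+M\Z_p^n$ have continuous densities $\mathfrak J$ and $\sigma_p$. Uniformly for $u\in\Z_p^k$ and $p\nmid M$,
\begin{equation}\label{local}
\sigma_p(u)=1+O(p^{-2}),\qquad
p^{k-n}\#\{x\bmod p:f(x)\equiv u\}=1+O(p^{-2}).
\end{equation}
Put $\mathfrak S=\prod_p\sigma_p$. Then, uniformly for $u\in\Z^k$,
\begin{equation}\label{rep}
\sum_{\substack{x\equiv\xi\ (M)\\ f(x)=u}}w(x/B)=B^{n-D}\big(\mathfrak S(u)\mathfrak J(B^{-1}\cdot u)+o(1)\big).
\end{equation}
\end{proposition}

By the implicit function theorem, for $w\ge0$ the local densities are positive at $f(x)$ whenever $x\notin\Sigma$ and, respectively, $w(x)>0$ or $x\in\xi+M\Z_p^n$.

\begin{proof}
We use Birch's form of Weyl's inequality \cite[\S\S2--3]{Bi}. Let $g$ be a system of at most $k$ integral forms of degree $j\ge2$, with $r(g)$ large in terms of $j,k,A$ and $\eta>0$. Let $g_0$ be any real polynomial of lower degree. Then the sum of $\e(\alpha\cdot g+g_0)$ over a box with sides at most $P$ is $O(P^{n-A})$, uniformly in $g_0$, unless some $q\le P^\eta$ satisfies $\|q\alpha_i\|\le P^{\eta-j}$ for all $i$.

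Put $S(\alpha)=\sum_{x\equiv\xi\,(M)}w(x/B)\e(\alpha\cdot f(x))$. Let $\mathfrak M$ consist of the points
\begin{equation}\label{arc}
\alpha_i=h_i/q+\gamma_iB^{-d_i},\qquad (h_1,\dots,h_k,q)=1,
\end{equation}
with $q\le B^{1/4}$ and $|\gamma|:=\max|\gamma_i|\le B^{1/4}$. We claim that
\begin{equation}\label{minor}
S(\alpha)\ll B^{n-D-k-2}\qquad(\alpha\notin\mathfrak M).
\end{equation}
Let $\theta_j=\frac14(4d)^{-j}$. Call $\alpha$ \emph{$j$-good} if some $q\le B^{\theta_j}$ satisfies $\|q\alpha_i\|\le B^{\theta_j-d_i}$ whenever $d_i>j$. Every $\alpha$ is $d$-good, and the $0$-good points lie in $\mathfrak M$. So suppose that $\alpha$ is $j$-good but not $(j-1)$-good.

Split the sum into progressions $x=\xi'+Mqy$, and put $P=B^{1-2\theta_j}$. On each progression, $w(x/B)$ and the phases of degree greater than $j$ combine into a smooth weight in $y$, whose derivatives of order $l$ are $O_l(P^{-l})$.

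If $j\ge2$, cut the range of $y$ into boxes of side $P$ and remove the weight by partial summation. Apply Birch's inequality, with $\eta=\theta_j$, to the forms of degree $j$ and the coefficients $(Mq)^j\alpha_i$. Its exceptional case would give $q'\ll B^{(j+1)\theta_j}$ with $\|q'\alpha_i\|\ll B^{(2j+1)\theta_j-d_i}$ for all $d_i\ge j$. Then $\alpha$ would be $(j-1)$-good. Hence $S(\alpha)\ll B^nP^{-A}$, and $A=2(dk+k+2)$ suffices.

If $j=1$, Poisson summation shows that $S(\alpha)$ is smaller than any power of $B$ unless $Mq\sum_{d_i=1}\alpha_i\nabla f_i$ is within $B^{3\theta_1-1}$ of $\Z^n$. As the linear forms are independent, this would make $\alpha$ $0$-good. This proves \eqref{minor}.

For \eqref{arc} with $q,|\gamma|\le2B^{1/4}$, Poisson summation gives $S(\alpha)=B^ns(h/q)I(\gamma)+O_A(B^{-A})$ for every $A$, where
\[
s(h/q)=(Mq)^{-n}\sum_{\substack{x\bmod Mq\\ x\equiv\xi\ (M)}}\e(h\cdot f(x)/q),\qquad
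I(\gamma)=\int w(x)\e(\gamma\cdot f(x))\,dx.
\]
Given $h/q$ and $\gamma$ with $\max(q,|\gamma|)$ large, choose $B$ so that this maximum is $2B^{1/4}$. Then $\alpha\notin\mathfrak M$, so \eqref{minor} applies. Taking $q=1$, or taking $\gamma=0$ and a weight with nonzero integral, we get
\[
I(\gamma)\ll(1+|\gamma|)^{-k-2},\qquad s(h/q)\ll q^{-k-2}.
\]
These are the Fourier transforms of the image measures. Fourier inversion gives the continuous densities and \eqref{local}. Integrating $S(\alpha)\e(-\alpha\cdot u)$ gives \eqref{rep}.
\end{proof}

\section{The cone attached to a variety}

\subsection{Construction}

\begin{proposition}\label{structure}
There is $k_0(d)$ such that the following holds if $n$ is large in terms of $d$. Let $X\subset\PP^{n-1}$ be geometrically integral of degree $d$ and contained in no hyperplane. Then $\widehat X=f^{-1}(Y)$ as schemes, for a regular system $f$ of $k\le k_0(d)$ forms and a cone $Y$.
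\end{proposition}

\begin{proof}
The codimension $c$ of $X$ is less than $d$, and $X$ is cut out as a set by forms of degree $d$. So $c$ general rational forms of degree $d$ vanishing on $X$ define a set having $\widehat X$ as a component. Start with the system consisting of these forms and $x_1$. We modify it without ever shrinking the $\Q$-algebra it generates.

Suppose that the current system has $k$ members. If its linear members are dependent, delete a redundant one. If $r(f)<r_0(d,k)$, take a combination of rank less than $r_0(d,k)$. The Galois conjugates of its coefficient vector span a space defined over $\Q$, of dimension at most $k$. So some nontrivial rational combination $g$ has rank less than $kr_0(d,k)$. A rational form of degree $j$ and rank $r$ is a sum of $O_j(r)$ products of two rational forms of lower degree \cite{BL}; see also \cite{LZ}. Replace one member occurring in $g$ by these factors.

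At each step the list of the numbers of forms of degrees $d,d-1,\dots,1$ decreases lexicographically, and it has finitely many possible successors. By K\"onig's lemma the process ends with $k\le k_0(d)$. After clearing denominators, the final system is regular if $n$ is large.

Now $\widehat X$ is a component of $f^{-1}(Z)$ for some closed $Z\subset\A^k$. By Lemma \ref{fibres}, the preimage of each geometric component of $Z$ is integral. Hence $\widehat X=f^{-1}(Y)$ with $Y=f(\widehat X)$ closed. This $Y$ is defined over $\Q$ and stable under $\Gm$. It has positive dimension because $x_1\in\Q[f]$.
\end{proof}

\subsection{Cones with an admissible vertex}
A cone is \emph{toric} if it is normal and a $\Q$-torus containing the image of $\Gm$ acts faithfully on it with a dense orbit. It is \emph{quadratic} if it is $\Gm$-equivariantly isomorphic over $\Q$ to a weighted homogeneous hypersurface
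\begin{equation}\label{quad}
Q(y_1,\dots,y_m)=g(z_1,\dots,z_s),
\end{equation}
where $Q$ is a nondegenerate quadratic form, and either $m\ge5$, or $m=4$ and $g\ne0$.

\begin{proposition}\label{vertex}
Let $\widehat X=f^{-1}(Y)$ with $f$ regular. If some admissible point $[x]$ of $X$ has $f(x)=0$ and $x\notin\Sigma$, then $Y$ is toric or quadratic.
\end{proposition}

\begin{proof}
Put $R=\Qb[Y][t_1,\dots,t_{n-k}]$, and let $\widehat R$ be its completion at the origin, with maximal ideal $\mathfrak m$. As $f$ is smooth at $x$, we have $\widehat R\cong\widehat{\mathcal O}_{X,[x]}[[t]]$.

\emph{Case} (T). We use a conjugacy argument in the spirit of Hauser and M\"uller \cite{HM}. The ring $\widehat R$ is the completion of an affine toric variety at its fixed point. So a torus $T_0$ of dimension $\dim R$ acts on $\widehat R$, faithfully on $\mathfrak m/\mathfrak m^2$. The torus $T_1=\Gm^2$ also acts, through the grading of $\Qb[Y]$ and the degree in the $t_i$. Their images generate a connected algebraic subgroup of $\mathrm{GL}(\mathfrak m/\mathfrak m^2)$, and each of its elements comes from an automorphism of $\widehat R$. Maximal tori in this group are conjugate. After conjugating the action of $T_0$, we may therefore assume that the two images commute.

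Let $\partial$ be a derivation of $\widehat R$ coming from $\operatorname{Lie}T_0$. Its component of bidegree $(0,0)$ is a derivation of $R$ with the same action on $\mathfrak m/\mathfrak m^2$. Hence the image of the algebraic group of bigraded automorphisms of $R$ contains that of $T_0$. This group is $\mathcal G\times\mathrm{GL}_{n-k}$, where $\mathcal G$ is the graded automorphism group of $Y$. So $\mathcal G$ has rank at least $\dim Y$.

The group $\mathcal G$ is defined over $\Q$ and has a maximal torus $T$ over $\Q$. This torus contains the central image of $\Gm$. A faithful torus action is generically free, so $T$ has a dense orbit. Finally, $Y$ is normal at $0$, hence everywhere by homogeneity.

\emph{Case} (Q). The embedding dimension of $Y$ at $0$ is $\dim Y+1$. Minimal homogeneous generators of $\Q[Y]$ therefore present $Y$ as a hypersurface $G=0$. The quadratic part of $G$ has rank $m\ge4$. After a graded linear change it is a nondegenerate form $Q(y)$; call the other variables $z$.

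The terms of order $j\ge3$ that involve $y$ lie in the ideal generated by the derivatives of $Q$. So a graded automorphism $y\mapsto y+(\text{terms of order }j-1)$ removes them, at the cost of terms of higher order. This process stops, because the order of a term is at most the weighted degree of $G$. We reach the shape \eqref{quad}. If $m=4$ and $g=0$, the vertex is of type (T) and the first case applies.
\end{proof}

\subsection{Examples}
{\sc Example 1.} For every nondegenerate $Q$ with $m\ge4$, all points of \eqref{SQ} are admissible. The locus $x=z=Q=0$ is of type (T), and the remaining singular point is of type (Q). For large $m$ we take $f=(x,Q,z)$ and $Y:u_0^3=u_1u_2$. Proposition \ref{toric} gives $a(Y)=1$ and $b(Y)=3$. So $N_U(B)\sim CB^{m-1}(\log B)^2$, in agreement with \cite{LWW}.

\smallskip
{\sc Example 2.} Let $f$ be a regular system arranged as a $2\times3$ matrix, and let $X$ be the locus where its rank is at most one. Then $Y$ is toric, while $X$ is neither a complete intersection nor $\Q$-Gorenstein.

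\smallskip
{\sc Example 3.} After doubling its weights, every cone occurs for varieties of fixed degree and arbitrarily large dimension. For instance, let $Q_1,\dots,Q_4$ be split quadratic forms in large disjoint sets of variables. By \eqref{rep}, counting points on $Q_1^3+\dots+Q_4^3=0$ amounts to a weighted count on the Fermat cubic surface, where Manin's conjecture is open. Large dimension alone therefore does not make Conjecture M easier.

\section{Outline of the proof and the exponents}

\subsection{Outline of the proof}
Summing \eqref{rep} over the integral points of $Y$ turns the count on $X$ into the sum \eqref{WD} with $\Phi=\mathfrak S\otimes\mathfrak J$. In this section we check that the resulting exponents are the predicted ones. In \S\S5 and 6 we evaluate \eqref{WD} for toric and quadratic cones. The theorems are deduced in \S7.

\subsection{Terminal models}
The first lemma is standard. It also shows that the exponents do not depend on the resolution.

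\begin{lemma}\label{inv}
The exponents of $X$ may be computed by \eqref{ab} on any locally factorial terminal variety $V$ that is projective and birational over $X$. The same holds equivariantly for $Y$.
\end{lemma}

\begin{proof}
For a resolution $\rho:V'\to V$ with exceptional divisors $E_i$, we have $\Pic V'=\Pic V\oplus\bigoplus\Z E_i$ and $K_{V'}=\rho^*K_V+\sum e_iE_i$ with $e_i>0$. Both $\rho^*$ and $\rho_*$ preserve effectivity, so $a$ is unchanged. A form in $\mathcal N$ that vanishes on $K_{V'}+aL$ vanishes on every $E_i$. So composition with $\rho_*$ identifies the two cones defining $b$. The equivariant proof is identical.
\end{proof}

We detect terminal singularities by $p$-adic volumes, as is done for rational singularities in \cite{AA}. Let $V$ be a normal Gorenstein variety over $\Q$, and fix a model over $\Z[1/N]$. For large $p$, local generators of the dualizing sheaf define a measure on the nonsingular points of $V(\Z_p)$.

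\begin{lemma}\label{term}
If the points reducing into the closure of $\operatorname{Sing}V$ have measure $O(p^{-2})$, then $V$ is terminal.
\end{lemma}

\begin{proof}
Take a resolution that is an isomorphism over the nonsingular locus, and an exceptional divisor $E$ with discrepancy $e$. For infinitely many $p$, the Lang--Weil estimate gives $\gg p^{\dim V-1}$ nonsingular $\mathbb F_p$-points of $E$ lying on no other exceptional divisor. Above each, the points where a local equation of $E$ has valuation one have measure $\gg p^{-\dim V-e}$. Thus $p^{-1-e}\ll p^{-2}$, and $e\ge1$.
\end{proof}

\subsection{Comparison of the exponents}

\begin{proposition}\label{exponents}
Let $\widehat X=f^{-1}(Y)$ with $f$ regular and $Y$ rationally connected. Then $a(X)=n-D+a(Y)$ and $b(X)=b(Y)$.
\end{proposition}

\begin{proof}
Let $V=\widetilde Y\times_{\A^k}\A^n$, with projection $\pi$ to $\widetilde Y$. By Lemma \ref{fibres}, $V$ is an integral complete intersection in $\widetilde Y\times\A^n$. It is nonsingular where $x\notin\Sigma$, hence in codimension four. So it is locally factorial.

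We show that $V$ is terminal. For large $p$, restrict Haar measure on $\Z_p^n$ to the points whose reduction lies outside $\Sigma$. By Hensel's lemma its image under $f$ has density
\[
p^{k-n}\#\{x\in\mathbb F_p^n\setminus\Sigma:f(x)\equiv u\}=1+O(p^{-2}),
\]
where we used \eqref{local} and $\dim\Sigma\le n-k-5$. Subtract this from $\sigma_p(u)$. In every fibre of $f$, the points reducing into $\Sigma$ thus have measure $O(p^{-2})$ with respect to $dx/df$. Integrating over $\widetilde Y(\Z_p)$, which has measure $O(1)$, verifies the hypothesis of Lemma \ref{term}.

The group $\Gm$ acts freely on the open subset $x\ne0$ of $V$, whose complement has codimension at least two. The quotient $W$ is projective and birational over $X$. It is locally factorial and terminal, and $\Pic W=\Pic^{\Gm}(V)$.

The map $\pi$ is flat with integral fibres, and its generic fibre has trivial class group and constant units. Hence $\pi^*:\Pic\widetilde Y\to\Pic V$ is an isomorphism, and $V$ has the same units as $\widetilde Y$. These units are constant, because the normalization of $\Q[Y]$ is positively graded. On both varieties, every line bundle therefore has a linearization that is unique up to a multiple of $L$. We obtain
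\[
\Pic^{\Gm}(\widetilde Y)\cong\Pic W.
\]
This isomorphism preserves $L$. By adjunction it sends $K_{\widetilde Y}-(n-D)L$ to $K_W$.

It also identifies the cones spanned by effective classes. Indeed, flatness makes $\Q[x]$ a free $\Q[f]$-module with a homogeneous basis $(e_j)$. An invariant section of $\pi^*\mathcal L$ is thus a sum $\sum s_je_j$, where $s_j$ is an invariant section of $\mathcal L-(\deg e_j)L$. Since a positive multiple of $L$ is effective on $\widetilde Y$, a nonzero such section places $\mathcal L$ in the effective cone. The converse is clear. Lemma \ref{inv} completes the proof.
\end{proof}

The same argument over $\Qb$ shows that $\Pic(\widetilde X_{\Qb})$ is finitely generated. So for these varieties \eqref{ab} agrees with the usual definition through numerical equivalence.

\section{Toric cones}

Let $Y$ be a toric cone whose open orbit has a rational point, and identify that orbit with the torus $T$. Let $\Gamma$ be the Galois group of the splitting field of $T$, and let $\Lambda$ be the lattice of geometric cocharacters. Then $Y$ corresponds to a $\Gamma$-stable strictly convex cone $\sigma\subset\Lambda_\R$. The action of $\Gm$ is a cocharacter $\lambda\in\Lambda^\Gamma$ in the interior of $\sigma$.

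Let $\Delta$ be the convex hull of $\sigma\cap\Lambda\setminus\{0\}$, and let $\lambda/a$ be the point where the ray through $\lambda$ enters $\Delta$. Consider the face containing $\lambda/a$ in its relative interior. There is a $\Gamma$-invariant rational linear form $\ell$ with $\ell\ge1$ on $\Delta$ and equality exactly on this face. It is positive on $\sigma\setminus\{0\}$, so the face is compact, and $\ell(\lambda)=a$.

Let $J$ be the set of lattice points of the face. Let $J_1,\dots,J_h$ be its $\Gamma$-orbits, with barycentres $v_1,\dots,v_h$. The polytope
\[
\Pi=\Big\{s\in\R_{\ge0}^h:\sum s_jv_j=\lambda\Big\}
\]
contains a point with all coordinates positive. Put $b=1+\dim\Pi$.

\begin{proposition}\label{toric}
We have $a(Y)=a$ and $b(Y)=b$, and $T(\Q)$ is well distributed.
\end{proposition}

Related counts, with other heights, are in \cite{BT1,San}. The factorization in Step 3 is that of Batyrev and Tschinkel \cite{BT1}. We use it through sums over ideals, as in \cite{TTT}, in place of contour integration.

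\begin{proof}
\emph{Step 1: the exponents.} Take $\widetilde Y$ to be $T$-equivariant, with boundary divisors $D_v$ indexed by the ray generators $v$ of its fan. Each element of $J$ is a sum of ray generators and has $\ell=1$, so it is itself a ray generator.

The $\Gamma$-invariant effective boundary divisors span the effective cone, and $K=-\sum D_v$. The relations in $\Pic^{\Gm}(\widetilde Y)\otimes\R$ are $\sum\langle\chi,v\rangle D_v=\langle\chi,\lambda\rangle L$, for the $\Q$-characters $\chi$ of $T$. An element $\gamma\in\mathcal N$ is therefore a $\Gamma$-invariant family $c_v\ge0$ with $\sum c_vv=\gamma(L)\lambda$. It satisfies
\[
\gamma(K+aL)=\sum c_v(\ell(v)-1)\ge0.
\]
Equality holds exactly for the families supported on $J$, and these form the cone over $\Pi$. Hence $a(Y)=a$ and $b(Y)=b$.

\smallskip
\emph{Step 2: passage to id\`ele classes.} By uniform approximation it suffices to treat $\Phi=\Phi_{\rm f}\otimes w$, where $w\in C_c(Y(\R))$ and $\Phi_{\rm f}=\prod\Phi_p$. Here each $\Phi_p$ is locally constant with compact support, and is the indicator of $Y(\Z_p)$ outside a large finite set $S$. The function $\Phi_{\rm f}$ is invariant under a compact open subgroup $\mathcal K=\prod\mathcal K_p$ of $T(\Ad_{\rm f})$, with $\mathcal K_p$ maximal for $p\notin S$.

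Put $\mathcal C=T(\Ad)/T(\Q)\mathcal K$. Define $\Log:\mathcal C\to\Lambda_\R^\Gamma$ by $\langle\chi,\Log g\rangle=-\log|\chi(g)|_{\Ad}$ for all $\Q$-characters $\chi$. This map is proper, since the group of classes of norm one is compact. Put $\delta(g)=\exp(-\ell(\Log g))$ and
\[
\varphi(c)=\sum_{y\in T(\R),\ [y]=c^{-1}}w(y)\delta(y)\qquad(c\in\mathcal C).
\]
For $y\in T(\R)$, let $v(y)\in\Lambda_\R$ satisfy $\langle\chi,v(y)\rangle=-\log|\chi(y)|$ for all geometric characters. Its $\Gamma$-average is $\Log y$. On the support of $w$, the vector $v(y)$ lies in a fixed translate of $\sigma$, so $\delta(y)$ decays exponentially in $|v(y)|$. The map $y\mapsto v(y)$ is proper, and $T(\R)\to\mathcal C$ is a covering of an open subgroup. Hence $\varphi$ is continuous and, for some $\eta>0$,
\begin{equation}\label{decay}
\varphi(c)\ll\exp(-\eta|\Log c|).
\end{equation}

Let $\nu$ be the measure on $T(\Ad_{\rm f})/\mathcal K$ with masses $\Phi_{\rm f}(g)\delta(g)$. Sort the points $t\in T(\Q)$ by their class $g$. Since $\delta(\lambda(B))=B^a$, we find
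\begin{equation}\label{unfold}
\sum_{t\in T(\Q)}\Phi_{\rm f}(t)w(\lambda(B)^{-1}t)=B^a\int\varphi(g\lambda(B))\,d\nu(g).
\end{equation}

\smallskip
\emph{Step 3: factorization of $\nu$.} The orbit $J_j$ defines a number field $K_j$ and a homomorphism $\iota_j:\operatorname{Res}_{K_j/\Q}\Gm\to T$. Let $\nu_j$ give mass $(N\mathfrak a)^{-1}$ to each integral ideal $\mathfrak a$ of $K_j$ prime to $S$. Put $\nu'=\nu_1\times\dots\times\nu_h$ and $\iota=\prod\iota_j$.

For $p\notin S$, the group $T(\Q_p)/\mathcal K_p$ is the lattice $\Lambda_p\subset\Lambda$ fixed by Frobenius. Write $[v]$ for the unit mass at $v$. The factors of $\nu$ and $\iota_*\nu'$ at $p$ are
\[
\sum_{v\in\sigma\cap\Lambda_p}p^{-\ell(v)}[v]
\qquad\text{and}\qquad
\prod_O\Big([0]-p^{-|O|}\Big[\sum_{v\in O}v\Big]\Big)^{-1},
\]
where $O$ runs over the Frobenius orbits in $J$ and products are convolutions. Thus $\nu=\nu_0*\iota_*\nu'$, where the factor of $\nu_0$ at $p\notin S$ is
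\begin{equation}\label{nu0}
[0]+\sum_{v\in\sigma\cap\Lambda_p,\ \ell(v)>1}c_p(v)p^{-\ell(v)}[v],\qquad |c_p(v)|\le2^{|J|}.
\end{equation}
At $p\in S$ its factor is that of $\nu$. There the valuation vectors lie in a translate of $\sigma$, and each occurs boundedly often. The values of $\ell$ on $\Lambda$ are discrete. So, after decreasing $\eta$,
\begin{equation}\label{moment}
\int\exp(\eta|\Log g|)\,d|\nu_0|(g)<\infty.
\end{equation}

\smallskip
\emph{Step 4: the limit.} Choose a compact open subgroup of the finite id\`eles of $K_j$ that contains all units outside $S$ and is mapped into $\mathcal K$. The corresponding quotient of the id\`ele class group is $\R\times\mathcal C_j$ with $\mathcal C_j$ compact. The first factor is the group of positive reals, embedded diagonally at infinity, with coordinate $-\log|\cdot|_{\Ad}$. An ideal $\mathfrak a$ then has first coordinate $\log N\mathfrak a$.

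Hecke's equidistribution theorem says that the number of ideals prime to $S$ with $N\mathfrak a\le x$ is asymptotic to a positive multiple of $x$, and that their images equidistribute in $\mathcal C_j$. Consequently $\nu_j$ has bounded mass on $[s,s+1]\times\mathcal C_j$, and its translate by $-s$ tends to a Haar measure as $s\to\infty$.

View $\nu'$ as a measure on $\R_{\ge0}^h\times\mathcal C'$, where $\mathcal C'=\prod\mathcal C_j$. Let $\exp:\Lambda_\R^\Gamma\to T(\R)$ be the exponential map. The integral in \eqref{unfold} is $\int\Psi_B\,d\nu_0$, where
\[
\Psi_B(c)=\int\varphi\Big(c\,\iota(\xi)\exp\Big(\lambda\log B-\sum s_jv_j\Big)\Big)\,d\nu'(s,\xi).
\]
The map $s\mapsto\sum s_jv_j$ has fibres of dimension $b-1$, and $\ell(\sum s_jv_j)=\sum s_j$. So the $s\ge0$ with image within distance one of a vector $v$ are covered by $O((1+|v|)^{b-1})$ unit cubes. By \eqref{decay},
\begin{equation}\label{dom}
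\Psi_B(c)\ll(\log B+|\Log c|)^{b-1}.
\end{equation}
We claim that, for fixed $c$,
\begin{equation}\label{limit}
\frac{\Psi_B(c)}{(\log B)^{b-1}}\longrightarrow\kappa_S\overline\varphi(c),\qquad
\overline\varphi(c)=\int_{\sum\R v_j}\int_{\mathcal C'}\varphi(c\,\iota(\xi)\exp v)\,d\xi\,dv,
\end{equation}
where $\kappa_S>0$ does not depend on $c$ or $\varphi$.

By the same covering bound we may suppose that $\varphi$ has compact support. Only $O((\log B)^{b-1})$ unit cubes then contribute, all within bounded distance of the affine span of $(\log B)\Pi$. Since $\Pi$ has a point with positive coordinates, all but $o((\log B)^{b-1})$ of these cubes have $\min s_j\ge\sqrt{\log B}$. On them the integrands are equicontinuous, so $\nu'$ may be replaced by Haar measure with error $o(1)$ per cube. Integration along the fibres produces the volume of $(\log B)\Pi$, and proves \eqref{limit}.

By \eqref{moment}, \eqref{dom} and dominated convergence, the limit \eqref{WD} exists and equals
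\[
\mu(\Phi)=\kappa_S\int\overline\varphi\,d\nu_0.
\]

\smallskip
\emph{Step 5: positivity.} Let $\Phi\ge0$ be positive at a point of $T(\Q)$. Translating, we may take this point to be $1$. Then $\Phi$ dominates a function as in Step 2 with $w\ge0$, $w(1)>0$, and $\Phi_p$ the indicator of $\mathcal K_p$ for $p\in S$. Enlarge $S$, keeping all the compact open subgroups fixed. This only decreases the test function. The function $\overline\varphi$ is unchanged and bounded, and $\overline\varphi(1)>0$. By \eqref{nu0}, $\nu_0$ tends in total variation to the unit mass at $1$. So $\int\overline\varphi\,d\nu_0>0$ for large $S$, and $\mu(\Phi)>0$.
\end{proof}

\section{Quadratic cones}

Let $Y\subset\A^{m+s}$ be given by \eqref{quad}. Write $G=Q-g$, let $e$ be its weighted degree, and let $D'$ be the sum of the weights.

\begin{proposition}\label{quadratic}
We have $a(Y)=D'-e$ and $b(Y)=1$. The nonsingular locus of $Y$ satisfies the Hasse principle and weak approximation. In suitable coordinates, the set of rational points with $y_1\ne0$ is well distributed. For $\Phi\in C_c(\Ad^{m+s})$, the number $\mu(\Phi)$ is the value at $0$ of the continuous density of $G_*(\Phi\,du)$.
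\end{proposition}

\begin{proof}
The singular locus lies in $\{y=0,\ g(z)=0\}$, which has codimension at least four in $Y$. So $Y$ is locally factorial. Being normal and positively graded, it has $\Pic^{\Gm}(Y)=\Z L$. Adjunction gives $K_Y=(e-D')L$. For large $p$, Gauss sums bound the $p$-adic density of $Q$ by $1+\sum_{j\ge1}p^{j-jm/2}\le2$. Substituting $y=py'$ shows that the points with $p\mid y$ have measure $O(p^{2-m})$. Lemmas \ref{term} and \ref{inv} now give the exponents.

A nondegenerate quadratic form in at least four variables represents every nonzero $p$-adic number, and it is isotropic if $m\ge5$. To approximate local points of $Y$, we may thus approximate $z$ first and then apply the Hasse--Minkowski theorem and weak approximation to the quadric $Q(y)=g(z)$.

We turn to the count. The form $Q$ pairs the variables of weight $j$ with those of weight $e-j$. After a graded linear change and a scaling, $G$ has integer coefficients and
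\[
Q=\sum_{i\le l}c_iy_{2i-1}y_{2i}+\sum_{i>2l}c_iy_i^2.
\]
Here $y_{2i-1}$ has weight less than $e/2$ for $i\le l$, and $y_1$ has the least weight among the $y_i$. By approximation, and by the action of a suitable integer, it suffices to count integral points in a class modulo $M$ with a product of smooth weights. The generating function, restricted to $y_1\ne0$, factors as $S_y(\alpha)S_z(\alpha)$.

Put $P=B^{e/2}$. Write $\alpha=h/q+\beta$ with $(h,q)=1$, $q\le P$ and $|\beta|\le1/(qP)$, and put $R=q(1+P^2|\beta|)$. We claim that
\begin{equation}\label{Sy}
S_y(\alpha)\ll B^\varepsilon P^mR^{-m/2}.
\end{equation}
Each square contributes $O(B^\varepsilon PR^{-1/2})$, by the classical estimate for quadratic sums.

Consider a pair $cyy'$ with ranges $B'\le PB^{-1/2}$ and $B''=P^2/B'$. The sum over $y'$ is negligible unless $\|cM\alpha y\|\le B^\varepsilon/B''$. This condition gives $\|cMhy/q\|<1/q$, so $q\mid cMy$, and then $|\beta y|\ll B^\varepsilon/B''$. The number of such $y\ne0$ is $O(B^\varepsilon B'/R)$, and there are none unless $R\ll B^\varepsilon B'$. They contribute $O(B^\varepsilon P^2/R)$, while $y=0$ contributes $O(P^2/B')$.

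In the first pair $y_1=0$ is excluded. So $S_y$ is negligible unless $R\ll B^\varepsilon B'$ for the shortest range $B'$. In that case every pair contributes $O(B^\varepsilon P^2/R)$. This proves \eqref{Sy}.

Take $R\le B^{1/4}$ as the major arcs. The set where $R\le R_0$ has measure $O(R_0^2/P^2)$. If $m\ge5$, then \eqref{Sy} and the trivial bound for $S_z$ show that the minor arcs contribute $o(B^{D'-e})$.

If $m=4$, it is enough to save a small power of $B$ in $S_z$. On the minor arcs, Dirichlet's theorem gives a reduced fraction with $|\alpha-h'/q'|\le q'^{-2}$ and $B^{1/4}\ll q'\ll B^{e-1/4}$. Choose a monomial of $g$. No other monomial is a multiple of it, because all have weighted degree $e$. Weyl differencing along its variables therefore leads to the usual sum of $\min(B_j,\|c\alpha h_1\cdots h_{j-1}\|^{-1})$ over $h_i\ll B_i$. Here $c$ is a nonzero integer, every $B_i\ge B$, and $B_1\cdots B_j=B^e$. By the divisor bound this sum is $O(B^{e-1/4+\varepsilon})$, which gives the saving.

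On the major arcs, restoring $y_1=0$ costs $O(B^{D'-e-1/2})$. Poisson summation then replaces $S_yS_z$ by $B^{D'}s(h/q)I(\gamma)$, with $\gamma=B^e\beta$ and notation as in \S2.2. We have
\[
s(h/q)I(\gamma)\ll\big(q(1+|\gamma|)\big)^{-2-\eta}
\]
for some $\eta>0$. Indeed, the variables $y$ supply the exponent $m/2$. When $m=4$, the extra $\eta$ follows from the minor arc bound for $S_z$, applied with $2B^{1/4}=q(1+|\gamma|)$.

The singular series and the singular integral thus converge absolutely, and Fourier inversion gives the stated limit. If $\Phi\ge0$ is positive at a rational point with $y_1\ne0$, then all local factors are positive, since that point is nonsingular.
\end{proof}

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}

Take $c(d)>k_0(d)+\max_{k\le k_0(d)}r_0(d,k)$.

\begin{proof}[Proof of Theorem \ref{thm2}]
The presentation and (i) are Propositions \ref{structure} and \ref{exponents}.

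For (ii), let $(x_v)$ lie in the Brauer--Manin set of $\widetilde X$. Let $S$ be a finite set of places containing $\infty$ and every $p$ for which $\sigma_p$, with $M=1$, has a zero on $\Z_p^k$. Since $\Q(\widehat X)=\Q(X)(t)$, the unramified Brauer group of $Y$ pulls back into $\operatorname{Br}\widetilde X$. It is finite modulo constants. So we may move each $x_v$ slightly, without changing the values of these classes, and lift it to $\widehat X\setminus\Sigma$ so that $f(x_v)$ is a nonzero nonsingular point of $Y$.

The family $(f(x_v))$ then satisfies the Brauer--Manin condition. Hence some $u\in Y(\Q)$ is close to $f(x_v)$ for all $v\in S$. By the implicit function theorem we may assume $f(x_v)=u$ for $v\in S$. After scaling, $u$ is integral and so is $x_p$ for each prime $p\in S$.

Apply \eqref{rep} with a congruence class approximating these $x_p$, and with $w\ge0$ concentrated near $x_\infty$. Let $B=1+j!$ with $j\to\infty$. Then $\mathfrak S(B\cdot u)\to\mathfrak S(u)>0$, and $\mathfrak J(u)>0$. So $f(x)=B\cdot u$ has a solution for large $j$, and $[x]$ is the required approximation.

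For (iii), write $a=a(X)$ and $b=b(X)$. Sum \eqref{rep}, with $M=1$, over the integral $u\in\mathcal U$ with $B^{-1}\cdot u\in f(\operatorname{supp}w)$. By \eqref{WD} there are $O(B^{a(Y)}(\log B)^{b-1})$ of them. Hence
\[
\tau(w):=\lim_{B\to\infty}\frac1{B^a(\log B)^{b-1}}\sum_{\substack{x\in\Z^n\\ f(x)\in\mathcal U}}w(x/B)=\mu(\mathfrak S\otimes\mathfrak J),
\]
where $\mathfrak S$ is extended by zero outside $\prod_p\Z_p^k$.

The functional $\tau$ is positive, so it is a Radon measure. Replacing $B$ by a multiple shows that it is homogeneous of degree $a$. Finiteness in \eqref{WD} forces $a(Y)\ge0$, so $a\ge n-D\ge2$. As $U$ is Zariski dense, some $x\in\Z^n\setminus\Sigma$ has $f(x)\in\mathcal U$. If $w\ge0$ and $w(x)>0$, then $\mathfrak S\otimes\mathfrak J$ is positive at $f(x)$. Thus $\tau\ne0$.

By homogeneity, $\tau$ gives positive mass to the unit ball and no mass to its boundary. So we may take $w$ to be the indicator of the ball. M\"obius inversion now gives \eqref{M} with
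\begin{equation}\label{const}
C=\frac{\tau\{x:|x|\le1\}}{2\zeta(a)}>0.\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Replace $\PP^{n-1}$ by the linear span of $X$, with the induced lattice and norm, and apply Theorem \ref{thm2}. The subvariety $f=0$ of $X$ is geometrically integral, of dimension $n-k-1>\dim X-c(d)$, and is not contained in $\Sigma$. So it has an admissible point outside $\Sigma$. By Proposition \ref{vertex}, $Y$ is toric or quadratic. In both cases it is geometrically rational.

Torsors under tori have property (BM), by Sansuc \cite[\S8]{Sa}. Quadratic cones have it by Proposition \ref{quadratic}. Theorem \ref{thm2}(ii) gives (i).

Suppose that $X$ has a nonsingular rational point. Then the Brauer--Manin set is nonempty, and it is stable under small changes at the real place. By (i), $X(\Q)$ is Zariski dense, and hence so is $Y(\Q)$. By Proposition \ref{toric} or \ref{quadratic}, the rational points of a dense $\Gm$-stable open subset of $Y$ are well distributed. Theorem \ref{thm2}(iii) gives (ii).
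\end{proof}

\section{Proofs of Corollaries \ref{cor1} and \ref{cor2}}

\begin{proof}[Proof of Corollary \ref{cor1}]
If $F=F_1F_2$ nontrivially over $\Qb$, then on $F_1=F_2=0$ the gradient vanishes and the Hessian has rank at most two. So $F$ is absolutely irreducible. At a singular point of $F=0$, the rank of the Hessian is the rank of the quadratic part of a local equation.

The proof of Theorem \ref{thm1} therefore gives $F=G(f)$, where either $G$ has a linear term or a graded automorphism brings $G=0$ to the shape \eqref{quad} with $m\ge5$. In the first case $Y$ is an affine space. The conclusions of Proposition \ref{quadratic} then follow by solving for one variable and taking Riemann sums. In the second case that proposition applies, and the automorphism preserves adelic Haar measure because its Jacobian is a rational constant.

In both cases the nonsingular locus of $Y$ satisfies the Hasse principle and weak approximation. So the proof of Theorem \ref{thm2}(ii) applies to every adelic point. Moreover, $\mathfrak S\otimes\mathfrak J$ is the density of a measure pushed forward by $f$, and $F_*=G_*f_*$. Hence $\tau(w)$ is the product of the local densities of $F$ at $0$, and \eqref{const} is the stated constant.
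\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
The system $f=(F_0,\dots,F_r)$ is regular. The cone $Y$ is toric, with open orbit $u_0\ne0$, and over $\Qb$ it is $u_1\cdots u_r=u_0^r$. In the notation of \S5,
\[
\Lambda=\{v\in\Z^r:r\mid v_1+\dots+v_r\},\qquad
\sigma=\R_{\ge0}^r,\qquad \lambda=(e,\dots,e).
\]
Thus $\ell$ is the mean of the coordinates and $a(Y)=e$. The set $J$ consists of the nonnegative integer vectors with sum $r$. It has $p(r)$ orbits under $S_r$, each with barycentre $(1,\dots,1)$. So $\Pi$ is a simplex of dimension $p(r)-1$. As in \S7, Sansuc's theorem, Proposition \ref{toric} and Theorem \ref{thm2} give \eqref{M}, with $a(X)=n-(r+1)e+e$ and $b(X)=p(r)$.
\end{proof}

\end{document}
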